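\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Planar viscous shocks under non-integrable perturbations]{Contraction and stability of planar viscous shocks in $\R^d$ under large non-integrable perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a planar viscous shock of a scalar conservation law in the whole space $\R^d$, $d\ge2$. The flux need not be convex, and neither the shock nor the perturbation is assumed small. We first prove that the $L^p$ distance to the shock contracts, and decays at the rate of the heat equation, up to a space-dependent shift. For $p=2$ the distance and the tilt of the level sets of the shifted shock form a Lyapunov functional, with explicit constants, for every viscosity. We then prove that every Lax shock is asymptotically stable under all bounded perturbations in $L^p$ with $p<d+1$, up to a displacement of the front whose gradient tends to zero. For perturbations in $L^2$ the convergence holds in $L^2$. The threshold $d+1$ is sharp: for $p>d+1$, every Lax shock is unstable under arbitrarily small perturbations in $L^p\cap L^\infty$.
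\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{eq}
u_t+\dv F(u)=\nu\Delta u,\qquad u(0,x)=u_0(x),
\end{equation}
where $x=(z,y)\in\R\times\R^{d-1}$, $d\ge2$, $\nu>0$, and $F=(f,F_\perp):\R\to\R\times\R^{d-1}$ is smooth. Consider a planar shock with normal in the $z$ direction and end states $u_-\ne u_+$. Replace $u$ by $(u-u_-)/(u_+-u_-)$, and pass to the frame moving with velocity $(F(u_+)-F(u_-))/(u_+-u_-)$. We may then assume that
\[
u_-=0,\qquad u_+=1,\qquad F(0)=F(1)=0 .
\]
A viscous profile exists exactly when Oleinik's condition holds:
\begin{equation}\label{oleinik}
f>0\quad\text{on }(0,1).
\end{equation}
The profile is the steady solution $U(z/\nu)$, where $U'=f(U)$ and $U(0)=\frac12$. We call it a Lax shock if in addition
\begin{equation}\label{lax}
f'(0)>0>f'(1).
\end{equation}
Both conditions hold for every admissible shock of a strictly convex normal flux.

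In one dimension, Freist\"uhler and Serre \cite{FS} proved that viscous shocks attract all $L^1$ perturbations. The $L^2$ theory is motivated by systems, where the $L^1$ contraction is not available. It gives contraction up to a shift $X(t)$, for inviscid shocks by Leger \cite{Leger}, and for viscous shocks by Kang and Vasseur \cite{KV} when the flux is close to the Burgers flux. With such a shift the $L^2$ contraction can fail for other convex fluxes \cite{KV}. Kang \cite{Kang} recovered it for weak shocks by means of a weight.

In several dimensions, large perturbations have mostly been studied when the cross-section is compact. Kenig and Merle \cite{KM} treated $L^1$ perturbations in cylinders through a Liouville theorem. On $\R\times\mathbb T^{d-1}$, Kang, Vasseur and Wang \cite{KVW} obtained an $L^2$ contraction for strong shocks and small perturbations, with a shift depending on all variables. Kang and Oh \cite{KO1,KO2} allowed large perturbations and obtained the decay rate $t^{-1/4}$ for integrable data. For a general convex flux, their result \cite{KO2} requires the shock to be weak, so that the Poincar\'e inequality on the torus controls the transverse variation. Chen, Cheng, Vasseur and Wang \cite{CCVW} recently applied relative entropy to the inviscid limit toward planar shocks of the Burgers equation.

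In the whole space there is no transverse Poincar\'e inequality, and the front bends. The results of Goodman \cite{Goodman} and of Hoff and Zumbrun \cite{HZ1,HZ2} concern small perturbations that are integrable in the normal direction. Shi and Wang \cite{SW} treat a class of large perturbations in $\R^2$. Serre \cite{Serre} points out a basic obstruction to a multi-dimensional $L^2$ theory: unless the equation is essentially one-dimensional, the flux is neither convex nor concave in some direction. To our knowledge, stability under general $L^2(\R^d)$ perturbations was not known, even for small ones.

Our aim is to obtain a contraction in the whole space without convexity or smallness, and to find out how slowly a perturbation may decay at infinity before the shock loses its stability.

\subsection{Main results}
We write $\|\cdot\|_p$ for the $L^p$ norm. For a function $V$ on $\R^d$, let $n=\nabla V/|\nabla V|$ where $\nabla V\neq0$, and define
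\begin{equation}\label{tilt}
\cA(V):=\int_{\R^d}\big(|\nabla V|-V_z\big)\,dx=\frac12\int_\R\int_{\{V=k\}}|n-e_1|^2\,d\mathcal H^{d-1}\,dk .
\end{equation}
This is the tilt excess of the level sets. It vanishes exactly when $V$ is a nondecreasing function of $z$ alone. The first result is the contraction.

\begin{theorem}\label{thm1}
Assume \eqref{oleinik}, and let $\nu>0$ and $u_0\in L^\infty(\R^d)$. Let $\Lambda>0$ be a bound for $|F''|$ on an interval containing $[0,1]$ and the range of $u_0$. Then there is a shift $Y(t,x)$, with $Y(0,\cdot)=0$, such that $V:=U((z+Y)/\nu)$ solves
\begin{equation}\label{Veq}
V_t+\dv F(V)-\nu\Delta V=\Lambda\,(u-V)\,|\nabla V| ,
\end{equation}
and $v:=u-V$ has the following properties, where $v_0=u_0-U(z/\nu)$.
\begin{enumerate}[(i)]
\item If $v_0\in L^p$ with $1\le p<\infty$, then $\|v(t)\|_p$ is nonincreasing, and
\begin{equation}\label{decay}
\|v(t)\|_r\le C_d\,(\nu t)^{-\frac d2(\frac1p-\frac1r)}\|v_0\|_p,\qquad p\le r\le\infty .
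\end{equation}
\item If $v_0\in L^2$, set $\lambda=\frac{\nu}{(d-1)\Lambda}$ and $\cE(t)=\|v(t)\|_2^2+\lambda\cA(V(t))$. Then $\cE(0)=\|v_0\|_2^2$, and for $0\le t_1\le t_2$,
\begin{equation}\label{lyap}
\cE(t_2)+\int_{t_1}^{t_2}\!\!\int\Big(2\nu|\nabla v|^2+\frac\Lambda2|\nabla V|v^2+\frac{\lambda\nu}2|\nabla V||\nabla n|^2\Big)dx\,dt\le\cE(t_1).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
A shift $X(t)$ is of no use in the whole space, since $U(z+X)-U(z)\notin L^2(\R^d)$ for $X\ne0$. A shift depending on all variables is meaningful only if it is controlled, and \eqref{lyap} provides that control. By \eqref{Veq}, $V$ solves \eqref{eq} up to a motion of its level sets with normal speed $\Lambda|v|$. The initial $L^2$ norm bounds this speed, the tilt and the curvature of the level sets. The contraction and \eqref{lyap} hold with the same proof on $\R\times\mathbb T^{d-1}$, for a flat torus of any size.
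\end{remark}

The second result is the asymptotic stability. Here the shift no longer depends on $z$.

\begin{theorem}\label{thm2}
Assume \eqref{oleinik} and \eqref{lax}, and let $\nu=1$. Let
\begin{equation}\label{pq}
2\le p<d+1,\qquad q:=\frac{(d-1)p}{d+1-p},
\end{equation}
and let $u_0-U\in L^p\cap L^\infty(\R^d)$. Then there is $T_0\ge1$ such that, for $t\ge T_0$, the set $\{u(t)=\frac12\}$ is the graph $z=h(t,y)$ of a smooth function, and
\[
\mathcal N(t):=\|u(t)-U(z-h(t,y))\|_{L^q\cap L^\infty(\R^d)}+\|\nabla h(t)\|_{L^q\cap L^\infty(\R^{d-1})}
\]
tends to $0$ as $t\to\infty$. Moreover, for each $M$ there are $\delta_0,C>0$ with the following property. If $\|u_0\|_\infty\le M$ and $\|u_0-U\|_p\le\delta_0$, then one can take $T_0=1$, and
\begin{equation}\label{orbital}
\sup_{t\ge1}\mathcal N(t)\le C\|u_0-U\|_p .
\end{equation}
\end{theorem}

\begin{remark}
For $p=2$ we have $q=2$ in every dimension. This case covers all bounded perturbations in $L^p$ with $p<2$ as well. If $2\le p<\frac{d+1}2$, then $q<d-1$. Since $h(t,y)\to0$ as $|y|\to\infty$, Sobolev's inequality then gives $\|h(t)\|_\infty\to0$, so $u(t)\to U$ uniformly with no shift.
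\end{remark}

The third result shows that $d+1$ is the critical exponent for every Lax shock.

\begin{theorem}\label{thm3}
Assume \eqref{oleinik} and \eqref{lax}, and let $\nu=1$. There is $\e_*>0$ such that for every $p>d+1$ and $\delta_0>0$ there are data with $\|u_0-U\|_{L^p\cap L^\infty}\le\delta_0$ and
\[
\limsup_{t\to\infty}\ \inf_{h}\Big(\|u(t)-U(z-h(y))\|_\infty+\|\nabla h\|_\infty\Big)\ge\e_* .
\]
The infimum is taken over all Lipschitz functions $h$ on $\R^{d-1}$.
\end{theorem}

\begin{remark}
Planar fronts of bistable reaction--diffusion equations behave differently. They are stable under perturbations that decay at infinity arbitrarily slowly \cite{MNT,RW}. A shock instead collects the mass that the characteristics bring to it. A tube of length $T$, radius $T^{1/2}$ and amplitude $T^{-1/2}$ tilts the front by an angle of order one, and its $L^p$ norm is of order $T^{(d+1-p)/(2p)}$. We leave open the endpoint $p=d+1$, and the asymptotic stability of shocks that violate \eqref{lax}.
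\end{remark}

\subsection{Main ideas of proof}
The relative entropy method produces one bad term, of size $v^2|\nabla V|$. Kang, Vasseur and Wang \cite{KVW} cancel it by adding a transport term to the equation of the reference function $V$. We take this idea from them, in the form \eqref{Veq}. Their smallness assumption serves to control the shift.

Our main observation is that the shift can be controlled without smallness if it is measured geometrically. All components of $\nabla V$ solve the same scalar Fokker--Planck equation. As a result, the flux drops out of the evolution of $\int G(\nabla V)$ whenever $G$ is convex and homogeneous of degree one. For $G(\xi)=|\xi|-\xi_1$, what remains is the computation familiar from forced mean curvature flow. The forcing costs $\int|\nabla V|v^2$, which is exactly the good term that the transport creates in the entropy inequality.

For Theorem \ref{thm2} we first treat small perturbations, with a variant of \eqref{Veq} that keeps $V$ monotone. Another choice of $G$ controls the slopes of the level sets in $L^q$. A Sobolev inequality along the front closes this estimate precisely when $p<d+1$. The shape of the profile is then controlled by the slopes, through a barrier argument.

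A large perturbation is the sum of a small one and an integrable one. We remove the integrable part with a Liouville theorem, a strategy used in cylinders in \cite{KM}. In the whole space the Liouville theorem follows from Theorem \ref{thm1}.

\subsection{Organization of paper}
Section \ref{sec2} contains two differential inequalities, and Section \ref{sec3} the proof of Theorem \ref{thm1}. In Section \ref{sec4} we deduce Theorem \ref{thm2} from a main proposition, which is proved in Section \ref{sec5}. Theorem \ref{thm3} is proved in Appendix \ref{app}.

\section{Preliminaries}\label{sec2}

From now on $\nu=1$. This is no loss, since $u(\nu t,\nu x)$ solves \eqref{eq} with unit viscosity and Theorem \ref{thm1} is invariant under this change. We put $m=d-1$, and write $a\simeq b$ when $a/b$ lies between two positive constants.

\subsection{Parabolic estimates}
We use the following classical facts (see \cite{Lieberman}). For bounded data, \eqref{eq} has a unique bounded solution, and the comparison principle holds. Each derivative of the solution is bounded on $\{t\ge\tau\}$, $\tau>0$, in terms of $F$, $\tau$ and $\|u_0\|_\infty$. The difference $\phi$ of two bounded solutions satisfies $\phi_t+\dv(B\phi)=\Delta\phi$ with $B$ bounded. Hence
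\begin{equation}\label{L1}
\|\phi(t)\|_1\le\|\phi(0)\|_1,\qquad \|\phi(t)\|_r\le Ce^{Ct}\|\phi(0)\|_r\quad(1\le r\le\infty).
\end{equation}
If $\phi_t+b\cdot\nabla\phi+c\phi-\Delta\phi=S$ in $Q=(t-\frac14,t]\times B_1(x)$, with $b$ and $c$ bounded, then
\begin{equation}\label{interior}
(|\phi|+|\nabla\phi|)(t,x)\le C\big(\|\phi\|_{L^r(Q)}+\|S\|_{L^\infty(Q)}\big),\qquad1\le r\le\infty .
\end{equation}
When $S=0$ and $b,c$ are Lipschitz, $|\nabla^2\phi|$ may be added on the left.

Integrations over $\R^d$ will be justified with the weights
\[
\Phi_R(x)=e^{-\sqrt{1+|x|^2}/R},\qquad |\nabla\Phi_R|+|\Delta\Phi_R|\le \frac CR\,\Phi_R\quad(R\ge1).
\]

\subsection{Relative entropy method}
In the next two lemmas, $u$ and $V$ take their values in a compact interval on which $|F''|\le\Lambda$.

\begin{lemma}\label{lem-ent}
Let $u$ solve \eqref{eq}, let $v=u-V$, and suppose that
\[
V_t+\dv F(V)-\Delta V=\Lambda Nv
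\]
for some function $N(t,x)$. Let $\eta\in C^2(\R)$ be convex, with $\eta\ge\eta(0)=0$. Then there is a vector field $\mathcal F$ with $|\mathcal F|\le C\eta(v)$ such that
\begin{equation}\label{ent}
\partial_t\eta(v)+\dv\mathcal F-\Delta\eta(v)+\eta''(v)|\nabla v|^2+\Lambda N\eta(v)\le\Lambda\big(v\eta'(v)-\eta(v)\big)\big(|\nabla V|-N\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $v_t+\dv(F(V+v)-F(V))-\Delta v=-\Lambda Nv$. Set $\mathcal F=\int_0^v\eta'(k)F'(V+k)\,dk$. Then
\[
\eta'(v)\dv\big(F(V+v)-F(V)\big)=\dv\mathcal F+\nabla V\cdot\int_0^v\big(\eta'(v)-\eta'(k)\big)F''(V+k)\,dk .
\]
By convexity, the last integral has modulus at most $\Lambda(v\eta'(v)-\eta(v))$. Multiplying the equation for $v$ by $\eta'(v)$ gives \eqref{ent}.
\end{proof}

\subsection{An inequality for the gradient}

\begin{lemma}\label{lem-grad}
Suppose that $V_t+\dv F(V)-\Delta V=S$, with $S$ locally Lipschitz in $x$, and let $\xi=\nabla V$. Let $G$ be convex and $C^2$ on an open set containing the range of $\xi$. Put $\cD_G=\sum_kD^2G(\xi)[\partial_k\xi,\partial_k\xi]$. Then, with $G$ and its derivatives evaluated at $\xi$,
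\begin{equation}\label{grad}
\partial_tG+\dv\big(F'(V)G-S\,DG\big)-\Delta G+\frac12\cD_G\le\frac12S^2\tr D^2G+\Lambda|\xi|\,|\xi\cdot DG-G| .
\end{equation}
\end{lemma}

\begin{proof}
Differentiating the equation gives
\begin{equation}\label{FP}
\partial_t\xi_k+\dv(F'(V)\xi_k)-\Delta\xi_k=\partial_kS .
\end{equation}
Multiply by $\partial_{\xi_k}G$ and sum over $k$. The result is
\[
\partial_tG+\dv\big(F'(V)G-S\,DG\big)-\Delta G+\cD_G=-S\tr(D^2G\,\nabla^2V)-(F''(V)\cdot\xi)(\xi\cdot DG-G).
\]
For symmetric matrices $A\ge0$ and $B$ one has $(\tr AB)^2\le\tr A\,\tr(BAB)$. Thus
\[
|S\tr(D^2G\,\nabla^2V)|\le|S|\,(\tr D^2G)^{1/2}\,\cD_G^{1/2},
\]
and \eqref{grad} follows from Young's inequality.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

\subsection{Definition of the shift function}
We solve \eqref{Veq} with $V(0)=U$. The nonlinearity is locally Lipschitz in $(V,\nabla V)$, so Duhamel's formula gives a local solution in $C^1_b(\R^d)$. The equation has the form $V_t+b\cdot\nabla V=\Delta V$ with $b=F'(V)-\Lambda vn$. The maximum principle gives $0\le V\le1$. Hence $b$, and then $\nabla V$, are bounded uniformly in time, and the solution is global.

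By Schauder's estimates, $V(t)$ is bounded in $C^{2,\alpha}(\R^d)$ for $t\ge1$, in terms of $F$, $\Lambda$ and $\|u_0\|_\infty$. The right side of \eqref{Veq} is locally Lipschitz in $x$ for $t>0$. Thus \eqref{FP} holds almost everywhere, with all terms in $L^r_{loc}$ for every $r<\infty$. The strong maximum principle gives $0<V<1$, and we define $Y:=U^{-1}(V)-z$.

\subsection{Contraction and decay}
Apply Lemma \ref{lem-ent} with $N=|\nabla V|$, so that the right side of \eqref{ent} vanishes. Take $\eta(v)=|v|^r$ with $r\ge2$. Multiply by $\Phi_R$, integrate, use Gronwall's lemma, and let $R\to\infty$. This gives, for $t_1\le t_2$,
\begin{equation}\label{Lr}
\|v(t_2)\|_r^r+\int_{t_1}^{t_2}\!\!\int\Big(2\big|\nabla|v|^{r/2}\big|^2+\Lambda|\nabla V||v|^r\Big)\le\|v(t_1)\|_r^r .
\end{equation}
For $1\le r<2$, use $\eta(v)=(v^2+\e^2)^{r/2}-\e^r$ and let $\e\to0$. It follows that $\|v(t)\|_r$ is nonincreasing for every $r\ge1$.

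The decay follows by Nash's argument \cite{Nash}. Apply the inequality $\|\phi\|_2^{2+4/d}\le C\|\nabla\phi\|_2^2\|\phi\|_1^{4/d}$ to $\phi=|v|^{r/2}$. Together with \eqref{Lr} it gives
\[
\|v(t_1+\tau)\|_r\le(C\tau^{-d/2})^{1/r}\|v(t_1)\|_{r/2},\qquad r\ge2 .
\]
Iterating with $r=2^jp$ and $\tau=2^{-j}t$, $j\ge1$, yields \eqref{decay} for $r=\infty$. The other cases follow by interpolation.

\subsection{The tilt estimate}
Let $\ell_\e=(|\xi|^2+\e^2)^{1/2}$ and $G_\e(\xi)=\ell_\e-\xi_1\ge0$. Direct computation gives
\[
|\xi||DG_\e|^2\le2G_\e,\qquad|\xi|^2\tr D^2G_\e\le|\xi|\Big(d-\frac{|\xi|^2}{\ell_\e^2}\Big),\qquad|\xi|\,|\xi\cdot DG_\e-G_\e|\le\e^2 .
\]
Apply Lemma \ref{lem-grad} with $S=\Lambda v|\xi|$. The first bound shows that $|S\,DG_\e|\le C(v^2|\xi|+G_\e)$. Therefore
\begin{align*}
\frac d{dt}\int G_\e\Phi_R+\frac12\int\cD_{G_\e}\Phi_R
&\le\frac{\Lambda^2}2\int v^2|\xi|\Big(d-\frac{|\xi|^2}{\ell_\e^2}\Big)\Phi_R\\
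&\quad+\frac CR\int(G_\e+v^2|\xi|)\Phi_R+\Lambda\e^2\int\Phi_R .
\end{align*}
On $\{\xi\ne0\}$ we have $\cD_{G_\e}\to|\xi||\nabla n|^2$ as $\e\to0$. Also $v^2|\xi|$ is integrable in space and time, by \eqref{Lr}. We use Gronwall's lemma, let $\e\to0$, and then let $R\to\infty$. By Fatou's lemma,
\[
\cA(V(t_2))+\frac12\int_{t_1}^{t_2}\!\!\int|\xi||\nabla n|^2\le\cA(V(t_1))+\frac{(d-1)\Lambda^2}2\int_{t_1}^{t_2}\!\!\int|\xi|v^2 .
\]
Multiply by $\lambda$ and add \eqref{Lr} with $r=2$. This proves \eqref{lyap}, and $\cE(0)=\|v_0\|_2^2$ because $\cA(U)=0$. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec4}

\subsection{The main proposition}
For functions $\phi$ on $\R^d$ and $\bar h$ on $\R^m$, write $U_{\bar h}(x)=U(z-\bar h(y))$ and
\[
\sigma[\phi,\bar h](y):=|\nabla\bar h(y)|+\sup_{z\in\R}\big(|\phi-U_{\bar h}|+|\nabla(\phi-U_{\bar h})|\big)(z,y).
\]

\begin{proposition}\label{prop}
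Assume \eqref{oleinik}, \eqref{lax} and \eqref{pq}. For each $M$ there are $\delta_0,C>0$ such that the following holds. If $\|u_0\|_\infty\le M$ and $\delta:=\|u_0-U\|_p\le\delta_0$, then there is a smooth function $\bar h(t,y)$ such that
\[
\|u(t)-U_{\bar h(t)}\|_q+\|\sigma[u(t),\bar h(t)]\|_{L^q\cap L^\infty}\le C\delta\qquad\text{for }t\ge1,
\]
and $\|\sigma[u(t),\bar h(t)]\|_\infty\to0$ as $t\to\infty$.
\end{proposition}

Suppose that $\phi$ is smooth and that $\sigma=\sigma[\phi,\bar h]$ is uniformly small. Then $\phi=\frac12$ only where $|z-\bar h|\le C\sigma$, and $\phi_z\ge f(\frac12)/2$ in this region. By the implicit function theorem, $\{\phi=\frac12\}$ is a smooth graph $z=h(y)$ with $|h-\bar h|+|\nabla h|\le C\sigma$. Consequently
\begin{equation}\label{graph}
\|\phi-U_h\|_{L^q\cap L^\infty}+\|\nabla h\|_{L^q\cap L^\infty}\le\|\phi-U_{\bar h}\|_q+C\|\sigma\|_{L^q\cap L^\infty}.
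\end{equation}
Thus Proposition \ref{prop} implies \eqref{orbital}.

\subsection{A Liouville theorem}

\begin{lemma}\label{liouville}
Let $W$ be a translate of $U$, or one of the constants $0$ and $1$. Let $u$ be a bounded solution of the equation in \eqref{eq} on $\R\times\R^d$, with $\sup_{t\in\R}\|u(t)-W\|_1<\infty$. Then $u\equiv W$.
\end{lemma}

\begin{proof}
If $W$ is constant, then $V\equiv W$ solves \eqref{Veq}, and the proof of \eqref{decay} applies. Letting the initial time tend to $-\infty$ gives $u\equiv W$. So we may assume $W=U$. Note that $\|u(t)-U\|_2$ is bounded.

\emph{Step 1.} We find times $t_k\to-\infty$ with $\|u(t_k)-U\|_\infty\to0$. Let $V_k$ be the function given by Theorem \ref{thm1} with initial time $-3k$. By \eqref{decay} and \eqref{lyap}, there is $t_k\in[-2k,-k]$ at which
\[
\|u-V_k\|_\infty\le Ck^{-d/2},\qquad\cA(V_k)\le C,\qquad\int|\nabla V_k||\nabla n_k|^2\le C/k .
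\]
Suppose that $|u(t_k,x_k)-U(z_k)|\ge a>0$ along a subsequence, where $x_k=(z_k,y_k)$. Along a further subsequence, $V_k(t_k,x_k+\cdot)\to V_*$ in $C^2_{loc}$, and $U(z_k+\cdot)\to U_*$ locally uniformly. The limit $U_*$ depends on $z$ only, and
\[
V_*-U_*\in L^1(\R^d),\qquad V_*(0)\ne U_*(0),\qquad\cA(V_*)<\infty .
\]
Moreover, the normal $n_*$ is locally constant on $\{\nabla V_*\ne0\}$.

Let $\nabla V_*(x_0)\ne0$, and let $\Pi$ be the hyperplane through $x_0$ with normal $n_*(x_0)$. Near any point where $\nabla V_*\neq0$, the function $V_*$ depends only on $n_*\cdot x$. Hence the set $\{x\in\Pi:\nabla V_*(x)=\nabla V_*(x_0)\}$ is open and closed in $\Pi$, and so equals $\Pi$. The same holds for all points near $x_0$. Therefore
\[
|\nabla V_*|-\partial_zV_*\ge c\,(1-n_*(x_0)\cdot e_1)
\]
on a slab, for some $c>0$. The slab has infinite volume, so $n_*(x_0)=e_1$.

Thus $V_*$ depends on $z$ only. An integrable function on $\R^d$ that depends only on $z$ vanishes, so $V_*=U_*$. This is a contradiction.

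\emph{Step 2.} By Step 1 and the $L^1$ bound, $\|u(t_k)-U\|_2\to0$. Let $\widetilde V_k$ be given by Theorem \ref{thm1} with initial time $t_k$, and fix $t$. By \eqref{lyap},
\[
\|u(t)-\widetilde V_k(t)\|_2\to0,\qquad\cA(\widetilde V_k(t))\to0 .
\]
Since $\widetilde V_k(t)$ is bounded in $C^2$, we obtain $\cA(u(t))=0$. So $u(t)-U$ is integrable and depends on $z$ only, and therefore vanishes.
\end{proof}

\subsection{Conclusion}
Let $M=\max\{1,\|u_0\|_\infty\}$. Take $R$ so large that
\[
\delta_R:=\|(u_0-U)\mathbf 1_{|x|>R}\|_p\le\delta_0 .
\]
Let $\bar u$ be the solution with data $U+(u_0-U)\mathbf 1_{|x|>R}$, and let $\bar h$ be given by Proposition \ref{prop} for $\bar u$. By \eqref{L1}, $\|u(t)-\bar u(t)\|_1$ is bounded.

We claim that $\|u(t)-\bar u(t)\|_\infty\to0$. If not, $|u-\bar u|(t_k,x_k)\ge a>0$ for some $t_k\to\infty$ and some $x_k$. Along a subsequence, the translates of $u$ and $\bar u$ by $(t_k,x_k)$ converge locally uniformly to entire solutions $u_*$ and $\bar u_*$. We have $\|\sigma[\bar u(t),\bar h(t)]\|_\infty\to0$. Hence, at each time, $\bar u_*$ is a translate of $U$ or one of the constants $0,1$. These are steady states, so $\bar u_*$ is independent of time by uniqueness. By Fatou's lemma, $\|u_*(t)-\bar u_*\|_1$ is bounded. Lemma \ref{liouville} gives $u_*=\bar u_*$, a contradiction.

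By interpolation, $\|u(t)-\bar u(t)\|_q\to0$. By \eqref{interior} with $r=q$, the function
\[
y\mapsto\sup_z\big(|u-\bar u|+|\nabla(u-\bar u)|\big)(t,z,y)
\]
tends to $0$ in $L^q\cap L^\infty(\R^m)$. Hence $\sigma[u(t),\bar h(t)]$ is uniformly small for large $t$, and $\{u(t)=\frac12\}$ is a graph. Proposition \ref{prop} and \eqref{graph} give
\[
\limsup_{t\to\infty}\mathcal N(t)\le C\delta_R ,
\]
with $C$ independent of $R$. The left side does not depend on $R$, and $\delta_R\to0$ as $R\to\infty$. \qed

\section{Proof of Proposition \ref{prop}}\label{sec5}

In this section, constants depend only on $F$, $d$, $p$ and $M$.

\subsection{A monotone reference solution}
Fix $\Lambda>0$ with $|F''|\le\Lambda$ on $[-M-1,M+1]$. Fix a smooth function $\chi(t)\in[0,1]$ that vanishes for $t\le1$ and equals $1$ for $t\ge2$. We now let $V$ be the solution of
\begin{equation}\label{Vmon}
\cL V=gV_z,\qquad V(0)=U,
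\end{equation}
where
\[
\cL:=\partial_t+F'(V)\cdot\nabla-\Delta,\qquad g:=\Lambda\chi(t)v,\qquad v:=u-V .
\]
As in Section \ref{sec3}, $V$ is global and $0<V<1$. It equals $U$ for $t\le1$. It is smooth, and each of its derivatives is uniformly bounded. By \eqref{FP}, $V_z$ solves a homogeneous linear equation with bounded coefficients, so $V_z>0$. Comparison with exponentials gives
\begin{equation}\label{crude}
V\le Ce^{Ct}e^{f'(0)z},\qquad1-V\le Ce^{Ct}e^{f'(1)z}.
\end{equation}
Hence $V_z\,dz$ is a probability measure for each $(t,y)$. The relation $V(t,\bar h(t,y),y)=\frac12$ defines a smooth function $\bar h$, with $\bar h=0$ for $t\le1$.

The deviation from the profile equation is $w:=V_z-f(V)$. It vanishes for $t\le1$, and by \eqref{Vmon} it satisfies
\begin{equation}\label{weq}
\cL w=-V_z\,F_\perp''(V)\cdot\nabla_yV+f''(V)|\nabla_yV|^2+\partial_z(gV_z)-f'(V)gV_z .
\end{equation}
For $t\ge1$ we put
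\[
\zeta:=|v|+|\nabla v|+|\nabla_yV|,\qquad\mu(t):=\big\|\,\zeta+|w|+|V_t|\,\big\|_\infty .
\]
The function $\mu$ is Lipschitz, and $\mu(1)\le C\delta$ by \eqref{L1} and \eqref{interior}. In the next three lemmas we assume that
\begin{equation}\label{boot}
\mu(t)\le\e_0\qquad\text{for }1\le t\le T,
\end{equation}
where $\e_0>0$ is a small constant. All constants are independent of $T$.

\subsection{The shape of the front}
Let $\omega=\sqrt{U(1-U)}$. By \eqref{lax}, $f(k)\simeq k(1-k)$ on $(0,1)$. Hence $U'\simeq\omega^2$ and $|\omega'|+|\omega''|\le C\omega$. Also $\omega\simeq e^{f'(0)z/2}$ for $z\le0$, and $\omega\simeq e^{f'(1)z/2}$ for $z\ge0$. Using $U'=f(U)$, we compute
\begin{equation}\label{gap}
f'(U)\omega'-\omega''=\frac{f(U)^2}{4\omega^3}\ge c_0\,\omega,\qquad c_0>0 .
\end{equation}
Write $\bar\omega=\omega(z-\bar h(t,y))$. For a small constant $\kappa>0$, define
\[
\rho(t,y):=\sup\Big\{e^{-\kappa(t-t')-\kappa|y-y'|}\,\zeta(t',z',y'):\ 1\le t'\le t,\ (z',y')\in\R^d\Big\}.
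\]

\begin{lemma}\label{lem-shape}
If $\e_0$ and $\kappa$ are small and \eqref{boot} holds, then for $1\le t\le T$,
\[
|\nabla V|\le C\bar\omega,\qquad|w|+|V-U_{\bar h}|\le C\rho\,\bar\omega,\qquad|\nabla\bar h|\le C\rho .
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Fix $(t,y)$ and let $Z=V-U_{\bar h}$. Then $Z=0$ at $z=\bar h$, and $Z_z=aZ+w$ with $|a-f'(U_{\bar h})|\le\Lambda|Z|$. Recall that $f'(U)=(\log U')'$. On any interval around $\bar h$ on which $|Z|\le\sqrt{\e_0}$, variation of constants gives
\[
|Z(z)|\le C\left|\int_{\bar h}^z\frac{\bar\omega(z)^2}{\bar\omega(z')^2}\,e^{\Lambda\sqrt{\e_0}|z-z'|}\,|w(z')|\,dz'\right| .
\]
For $z'$ between $\bar h$ and $z$ we have $\bar\omega(z)\le Ce^{-c|z-z'|}\bar\omega(z')$. So $|Z|\le C\e_0$ on the interval. By continuity the formula is then valid on the whole line, and it yields
\begin{equation}\label{ode}
|Z|\le C\e_0,\qquad|Z|\le C\bar\omega\,\sup_{z}\frac{|w|}{\bar\omega}.
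\end{equation}
At $z=\bar h$ we have $V_z\ge f(\frac12)-\e_0$. Hence $|\bar h_t|+|\nabla\bar h|\le C\e_0$ and $|\nabla\bar h|\le C\rho$. The third derivatives of $\bar h$ are bounded, so $|\Delta\bar h|\le C\sqrt{\e_0}$ by interpolation.

\emph{Step 2.} Let
\[
K=\sup_{[1,T]\times\R^d}\frac{|\nabla V|+|\nabla^2V|}{\bar\omega}.
\]
This number is finite, by \eqref{crude}, the bound $|\bar h|\le CT$, and \eqref{interior} applied to $V$ and $1-V$. Fix $t_0\in[1,T]$ and $y_0\in\R^m$, and set
\[
W=\bar\omega\,\exp\Big(\kappa(t_0-t)+\kappa\sqrt{1+|y-y_0|^2}\Big).
\]
By \eqref{gap} and Step 1,
\[
\cL W\ge\big(c_0-C\sqrt{\e_0}-C\kappa\big)W\ge\frac{c_0}2W .
\]
By \eqref{weq}, $|\cL w|\le CK\zeta\bar\omega\le CK\rho(t_0,y_0)W$ for $1\le t\le t_0$. The function $w$ is bounded and vanishes at $t=1$. The maximum principle therefore gives $|w|\le CK\rho(t_0,y_0)W$. We evaluate at $t=t_0$, $y=y_0$ and use \eqref{ode}. Since $(t_0,y_0)$ is arbitrary,
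\begin{equation}\label{Kbound}
|w|+|Z|\le CK\rho\,\bar\omega\qquad\text{on }[1,T]\times\R^d .
\end{equation}

\emph{Step 3.} Since $\rho\le\e_0$, \eqref{Kbound} shows that $V\le C(1+K\e_0)\bar\omega$ for $z\le\bar h+2$. Likewise $1-V\le C(1+K\e_0)\bar\omega$ for $z\ge\bar h-2$. The weight $\bar\omega$ varies by a bounded factor on unit cylinders. Applying \eqref{interior} to $V$ and to $1-V$ gives $K\le C(1+K\e_0)$. Thus $K\le C$ if $\e_0$ is small, and the lemma follows.
\end{proof}

\subsection{The perturbation on the front}
Define
\[
\gamma(t,y):=\Big(\int_\R|v|^qV_z\,dz\Big)^{1/q}.
\]

\begin{lemma}\label{lem-trace}
If $\e_0$ is small and \eqref{boot} holds, then
\[
\sup_{0\le t\le T}\|v(t)\|_p^p+\int_0^T\!\!\int\big|\nabla|v|^{p/2}\big|^2dx\,dt+\int_1^T\!\!\int\gamma^p\,dy\,dt\le C\delta^p .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem-ent} with $N=\chi V_z$ and $\eta(v)=|v|^p=:\psi^2$. The right side of \eqref{ent} is at most $C\psi^2(|\nabla_yV|+1-\chi)$. With the weights $\Phi_R$, Gronwall's lemma first gives $\|v(t)\|_p\le Ce^{Ct}\delta$. We use this for $t\le2$, and let $R\to\infty$, to obtain
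\begin{equation}\label{Lp}
\|v(t)\|_p^p+\int_0^t\!\!\int\big(|\nabla\psi|^2+V_z\psi^2\big)\le C\delta^p+C\int_1^t\!\!\int|\nabla_yV|\psi^2<\infty
\end{equation}
for $1\le t\le T$.

Let $J(t,y)=\int(\psi_z^2+V_z\psi^2)\,dz$. We have $\psi(z)^2\le2\psi(z')^2+2|z-z'|J$. Integrate this against the probability measure $V_z(z')\,dz'$, and use $V_z\le C\bar\omega$. The result is
\begin{equation}\label{pointwise}
\psi^2\le C(1+|z-\bar h|)\,J .
\end{equation}
By \eqref{boot} and Lemma \ref{lem-shape}, $|\nabla_yV|\le C\sqrt{\e_0\bar\omega}$. Hence $\int|\nabla_yV|\psi^2dz\le C\sqrt{\e_0}\,J$, and the last term in \eqref{Lp} is absorbed by the left side. Finally, \eqref{pointwise} gives
\[
\gamma^q\le CJ^{q/p}\int(1+|z-\bar h|)^{q/p}\,\bar\omega\,dz\le CJ^{q/p},
\]
that is, $\gamma^p\le CJ$.
\end{proof}

\subsection{The slopes of the level sets}
Write $\xi=\nabla V=(\xi_1,\xi')$, and define
\[
s:=\frac{\xi'}{\xi_1},\qquad\theta:=\min\{|s|,1\},\qquad P(t,y):=\int_\R\theta^q\,\xi_1\,dz .
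\]
The next lemma is the place where $p<d+1$ is needed.

\begin{lemma}\label{lem-slope}
If $\e_0$ is small and \eqref{boot} holds, then
\[
\sup_{1\le t\le T}\|\nabla_yV(t)\|_q^q+\|P\|_{L^{1+2/m}((1,T)\times\R^m)}\le C\delta^q .
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Note that $q\ge p\ge2$. On the half space $\{\xi_1>0\}$ consider
\[
G(\xi)=(\xi_1^q+|\xi'|^q)^{1/q}-\xi_1=\xi_1H(s),\qquad H(s)=(1+|s|^q)^{1/q}-1 .
\]
This function is convex, $C^2$, and homogeneous of degree one. Its Hessian is
\[
D^2G[\dot\xi,\dot\xi]=\xi_1D^2H(s)[\dot s,\dot s],\qquad\dot s=(\dot\xi'-s\dot\xi_1)/\xi_1 .
\]
With $r=|s|$, the radial eigenvalue of $D^2H$ is $(q-1)r^{q-2}(1+r^q)^{1/q-2}$. The other eigenvalues equal $r^{q-2}(1+r^q)^{1/q-1}$. It follows that
\begin{gather*}
G\simeq|\xi|\theta^q,\qquad|DG|\le C\theta^{q-1},\qquad\xi_1\tr D^2G=\tr D^2H+D^2H[s,s]\le C\theta^{q-2},\\
\cD_G\ge c\,\xi_1|s|^{q-2}|\nabla s|^2\quad\text{where }|s|\le1 .
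\end{gather*}
Since $|\xi|$ is bounded, we also have $|\xi'|^q\le CG$.

Apply Lemma \ref{lem-grad} with $S=g\xi_1$. The last term of \eqref{grad} vanishes by homogeneity. Moreover $S^2\tr D^2G\le Cv^2\theta^{q-2}\xi_1$. By Young's inequality,
\[
v^2\theta^{q-2}\xi_1+|S\,DG|\le C\big(|v|^q\xi_1+G\big).
\]
The function $|v|^q\xi_1$ is integrable on $(1,T)\times\R^d$, since $v$ is bounded and $q\ge p$. Also $G=0$ at $t=1$. With the weights $\Phi_R$, Gronwall's lemma shows that
\[
E:=\sup_{1\le t\le T}\int G\,dx+\int_1^T\!\!\int\cD_G\,dx\,dt
\]
is finite. Letting $R\to\infty$ and using H\"older's inequality in $z$, we then obtain
\begin{equation}\label{E1}
E\le C\int_1^T\!\!\int v^2\theta^{q-2}\xi_1\,dx\,dt\le C\int_1^T\!\!\int\gamma^2P^{1-2/q}\,dy\,dt .
\end{equation}

\emph{Step 2.} We estimate $P$ in terms of $E$. First, $\int P\,dy\le C\int G\,dx\le CE$. Next let $2\le j\le d$. We have $\partial_j\xi_1=\partial_1\xi_j$, and $\xi_j\to0$ as $|z|\to\infty$, locally uniformly in $y$. Integration by parts in $z$ gives, in the sense of distributions,
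\[
\partial_jP=\int\big(\xi_1\,\partial_j\theta^q-\xi_j\,\partial_1\theta^q\big)\,dz .
\]
The gradient of $\theta^q$ vanishes almost everywhere on $\{|s|\ge1\}$, and $|\xi_j|\le\xi_1$ elsewhere. Hence
\[
|\nabla P|\le C\int_{|s|<1}\xi_1|s|^{q-1}|\nabla s|\,dz\le CP^{1/2}\Big(\int\cD_G\,dz\Big)^{1/2}.
\]
Thus $\int_1^T\|\nabla P^{1/2}\|_2^2\,dt\le CE$. Apply the Gagliardo--Nirenberg inequality on $\R^m$,
\begin{equation}\label{GN}
\|\phi\|_{2+4/m}^{2+4/m}\le C\|\nabla\phi\|_2^2\,\|\phi\|_2^{4/m},
\end{equation}
to $\phi=P^{1/2}$, and integrate in time. This yields $\|P\|_{L^{1+2/m}}\le CE$.

\emph{Step 3.} The definition of $q$ in \eqref{pq} is equivalent to
\[
\frac2p+\Big(1-\frac2q\Big)\frac m{m+2}=1 .
\]
So H\"older's inequality in \eqref{E1}, together with Lemma \ref{lem-trace}, gives
\[
E\le C\|\gamma\|_{L^p}^2\,\|P\|_{L^{1+2/m}}^{1-2/q}\le C\delta^2E^{1-2/q}.
\]
Hence $E\le C\delta^q$, and the lemma follows.
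\end{proof}

\subsection{Conclusion}
Fix $\e_0$ and $\kappa$ so that the three lemmas hold, and assume \eqref{boot}. For $t\ge\frac14$, $v$ solves a homogeneous linear equation with bounded coefficients. By \eqref{interior} and Lemma \ref{lem-trace}, $\|v(t)\|_{L^p\cap L^\infty}\le C\delta$ for $\frac12\le t\le T$. In particular $\|v(t)\|_q\le C\delta$.

By \eqref{FP}, each component of $\nabla_yV$ solves a linear equation whose source is bounded by $C\chi|\nabla v|$. Applying \eqref{interior} twice, we find for $1\le t\le T$ that
\begin{equation}\label{local}
\big(\zeta+|\nabla\nabla_yV|\big)(t,x)\le C\big\|\,|v|+|\nabla_yV|\,\big\|_{L^q((t-\frac12,t)\times B_2(x))}\le C\delta .
\end{equation}
So $\rho\le C\delta$, and $|w|\le C\delta$ by Lemma \ref{lem-shape}. Then $|\nabla w|\le C\delta$ by \eqref{weq} and \eqref{interior}. Finally,
\[
V_t=w_z+\Delta_yV-F_\perp'(V)\cdot\nabla_yV+gV_z=O(\delta).
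\]
Thus $\mu\le C\delta$ on $[1,T]$. Choose $\delta_0$ with $C\delta_0<\e_0/2$. By continuity of $\mu$, \eqref{boot} and all its consequences hold for every $T$.

Write $u-U_{\bar h}=v+Z$, where $Z=V-U_{\bar h}$. We have
\[
Z_z=f(V)-f(U_{\bar h})+w,\qquad\nabla_yZ=\nabla_yV+U'(z-\bar h)\nabla\bar h .
\]
Lemma \ref{lem-shape} therefore gives
\[
\sigma[u(t),\bar h(t)]\le C\rho(t,\cdot),\qquad\|u(t)-U_{\bar h(t)}\|_q\le C\delta+C\|\rho(t)\|_q .
\]
By the first inequality in \eqref{local},
\[
\rho(t,y)^q\le C\int_{1/2}^t\int e^{-\kappa(t-t')-\kappa|y-y'|}\big(|v|^q+|\nabla_yV|^q\big)(t',z',y')\,dz'dy'dt' .
\]
Integration in $y$ gives $\|\rho(t)\|_q\le C\delta$. This proves the uniform bound in Proposition \ref{prop}.

It remains to prove that $\|\rho(t)\|_\infty\to0$, and for this it suffices that $\|\zeta(t)\|_\infty\to0$. Lemma \ref{lem-trace} and the analogue of \eqref{GN} on $\R^d$ show that $|v|^{p(1+2/d)}$ is integrable on $(1,\infty)\times\R^d$. All derivatives of $v$ are bounded there. So $v(t)$ and $\nabla v(t)$ tend to $0$ uniformly.

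Suppose next that $|\nabla_yV(t_k,x_k)|\ge2a>0$ with $t_k\to\infty$. Then $|\nabla_yV|\ge a$ on space-time balls of a fixed radius around these points. On those balls $\theta$ is bounded below, and $|z-\bar h|$ is bounded by Lemma \ref{lem-shape}. The positive function $V_z$ solves a homogeneous linear equation with bounded coefficients, and it is bounded below on $\{z=\bar h\}$. By Harnack's inequality it is bounded below on the balls too. Hence $P$ is bounded below on a set of infinite measure in $(1,\infty)\times\R^m$. This contradicts Lemma \ref{lem-slope}, and the proof of Proposition \ref{prop} is complete. \qed

\appendix
\section{Proof of Theorem \ref{thm3}}\label{app}

Let $b=F_\perp'(0)/f'(0)\in\R^m$, so that the characteristics of the state $0$ are parallel to $(1,b)$. Let $A\in(0,1)$ be a small constant to be fixed. For large $T$ put
\[
R=T^{1/2}\log T,\qquad\ell=AR,\qquad\delta=\ell/T,\qquad\phi_T=\delta\,\mathbf 1_{\{-2T<z<-T,\ |y-bz|<R\}} .
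\]
The mass of $\phi_T$ is $M_T=\ell\,|B_R|$, where $B_R\subset\R^m$. For $p>d+1$,
\begin{equation}\label{small}
\|\phi_T\|_p^p\le CT^{(d+1-p)/2}(\log T)^{p+m}\to0,\qquad\|\phi_T\|_\infty\to0 .
\end{equation}
We first show that this perturbation displaces the front by a distance of order $\ell$.

\begin{lemma}\label{lem-tube}
There are $A,a,a_1\in(0,\frac18)$ such that for all large $T$ the following holds. The solution with data $U+\phi_T$ satisfies $u(\tau,z_0,y_0)\ge a_1$ at some time $\tau\simeq T$ and some point with $z_0\le-a\ell$.
\end{lemma}

\begin{proof}
By comparison, $U\le u\le1$. Also $\int(u-U)\,dx=M_T$ at all times. The constants $C$ and $C_1$ below do not depend on $A$ or $T$, and $T$ is taken large after $A$. In particular $T\le\ell^2$.

\emph{Step 1: a barrier.} We use a supersolution in the style of Fife and McLeod \cite{FM}. Let $\Lambda=\sup_{[0,2]}|f''|$ and $c_1=f'(0)/4$. Choose $L$ with $f'\ge2c_1$ on $[0,2U(-L)]$. Set
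\[
\beta=\min\{1,e^{c_1(z+2T-c_1t)}\},\qquad\hat u=U(z+\Lambda\delta t)+\delta\beta,\qquad\tau=\frac{2T-L}{c_1+\Lambda\delta}.
\]
With $U$ and $U'$ evaluated at $z+\Lambda\delta t$, we have
\[
\hat u_t+f(\hat u)_z-\hat u_{zz}=U'\big(\Lambda\delta+f'(\hat u)-f'(U)\big)+\delta\big(\beta_t+f'(\hat u)\beta_z-\beta_{zz}\big).
\]
The first term is nonnegative. For $t\le\tau$, the region $\{\beta<1\}$ lies in $\{z+\Lambda\delta t\le-L\}$, where $f'(\hat u)\ge2c_1$. The corner of $\beta$ is concave. So the second term is nonnegative as well, and $u\le\hat u$ for $t\le\tau$. Choose $C_1\ge1$ with $L+\Lambda\delta\tau\le C_1\ell$. Then
\begin{equation}\label{barrier}
u\le U(z+C_1\ell)+\delta\quad\text{for }t\le\tau,\qquad u(\tau)\le U(z+C_1\ell)+\delta e^{c_1(z+C_1\ell)} .
\end{equation}

\emph{Step 2: the flux near the front.} Let $\Psi=\exp\big(z/\ell-\sqrt{1+|y|^2/R^2}\big)$. Then
\[
\Psi_z=\Psi/\ell,\qquad|\nabla_y\Psi|\le A\Psi/\ell,\qquad|\Delta\Psi|\le C\Psi/\ell^2 .
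\]
By \eqref{lax}, $|F_\perp|\le Cf$ on $[0,1]$. So for small $A$,
\[
\frac d{dt}\int(u-U)\Psi\ge\frac1{2\ell}\int f(u)\Psi-\frac C\ell\int f(U)\Psi-\frac C{\ell^2}\int(u-U)\Psi .
\]
Here $0\le\int(u-U)\Psi\le\int(1-U)\Psi\le C\ell R^m$, and $\int f(U)\Psi\le CR^m$. If $A|b|\le1$, then $\Psi\ge1/C$ on $\Sigma=\{z\ge-2C_1\ell,\ |y-bz|\le2R\}$. Integration in time gives
\begin{equation}\label{flux}
\int_0^\tau\!\!\int_\Sigma\big(f(u)+f(U)\big)\le C(\ell^2+T)R^m\le C\ell M_T .
\end{equation}

\emph{Step 3: the mass stays in the tube.} Let $\psi=\varphi((y-bz)/R)$, where $\varphi\in C_c^\infty(B_2)$, $0\le\varphi\le1$, and $\varphi=1$ on $B_1$. With $\widetilde F=F_\perp-bf$,
\[
\frac d{dt}\int(u-U)\psi=\frac1R\int\big(\widetilde F(u)-\widetilde F(U)\big)\cdot\nabla\varphi+\int(u-U)\Delta\psi .
\]
On $\Sigma$ we use $|\widetilde F|\le Cf$ and \eqref{flux}. For $z\le-2C_1\ell$ we have $u\le2\delta$ by \eqref{barrier}. Since $\widetilde F'(0)=0$, it follows that $|\widetilde F(u)-\widetilde F(U)|\le C\delta(u-U)$ there. As $\delta\tau\le C\ell$, we obtain
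\[
\Big|\int(u(\tau)-U)\psi-M_T\Big|\le C\Big(A+\frac T{R^2}\Big)M_T .
\]
We fix $A$ so that the right side is at most $M_T/2$ for large $T$.

\emph{Step 4.} Consider the integral $\int(u(\tau)-U)\psi\ge M_T/2$. By \eqref{barrier} and $u\le1$, the regions $z\le-C_1\ell$ and $z\ge0$ contribute at most $CR^m=o(M_T)$. With $a=2^{-m-3}$, the region $-a\ell<z<0$ contributes at most $M_T/8$. The remaining part of the support of $\psi$ has volume at most $2^mC_1M_T$, and it contributes at least $M_T/4$. So it contains a point where $u(\tau)\ge a_1:=2^{-m-3}/C_1$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm3}.}
Let $u_0=U+\sum_{k\ge1}\phi_{T_k}$, and let $u_k$ be the solution with data $U+\sum_{j\le k}\phi_{T_j}$. Denote by $\tau_k$, $\ell_k$ and $(z_k,y_k)$ the quantities of Lemma \ref{lem-tube} for $T=T_k$. By \eqref{small} and \eqref{L1}, we can choose $T_k$ increasing so fast that $u_0\le1$ and
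\[
\|u_0-U\|_{L^p\cap L^\infty}\le\delta_0,\qquad\sum_{j\le k}M_{T_j}\le2M_{T_k},\qquad\|u(\tau_k)-u_k(\tau_k)\|_\infty\le\tfrac14 .
\]
By comparison and Lemma \ref{lem-tube}, $u(\tau_k,z_k,y_k)\ge a_1$.

Let $k$ be large, and suppose that
\[
\|u(\tau_k)-U_h\|_\infty+\|\nabla h\|_\infty\le\e\le a_1/2
\]
for some Lipschitz function $h$. Then $U(z_k-h(y_k))\ge a_1/2$, so $h(y_k)\le-a\ell_k+C$. Hence $h\le-\frac34a\ell_k+C$ on the ball $|y-y_k|\le a\ell_k/(4\e)$. For $y$ in this ball and $-\frac12a\ell_k<z<-\frac14a\ell_k$, we get $u(\tau_k)-U\ge\frac34$. Therefore $u_k(\tau_k)-U\ge\frac12$ on the same set. Since $u_k\ge U$, conservation of mass gives
\[
2M_{T_k}\ge c\,\ell_k(\ell_k/\e)^m\ge c'(A/\e)^mM_{T_k},
\]
where $c,c'>0$ depend only on $d$. Thus $\e$ is bounded below by a positive constant that depends only on $F$ and $d$. As $\tau_k\to\infty$, this proves the theorem. \qed

\begin{thebibliography}{99}

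\bibitem{CCVW}
{\sc Chen, G., Cheng, J., Vasseur, A.~F., and Wang, Y.}
Relative entropy and the inviscid limit for planar shocks of the multi-D Burgers' equation.
arXiv:2610.19303 (2026).

\bibitem{RW}
{\sc de Rijk, B., and van Winden, J.}
Stability and dynamics of planar fronts in reaction-diffusion systems under nonlocalized perturbations.
arXiv:2601.05832 (2026).

\bibitem{FM}
{\sc Fife, P.~C., and McLeod, J.~B.}
The approach of solutions of nonlinear diffusion equations to travelling front solutions.
{\em Arch. Ration. Mech. Anal. 65} (1977), 335--361.

\bibitem{FS}
{\sc Freist\"uhler, H., and Serre, D.}
$L^1$ stability of shock waves in scalar viscous conservation laws.
{\em Comm. Pure Appl. Math. 51} (1998), 291--301.

\bibitem{Goodman}
{\sc Goodman, J.}
Stability of viscous scalar shock fronts in several dimensions.
{\em Trans. Amer. Math. Soc. 311} (1989), 683--695.

\bibitem{HZ1}
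{\sc Hoff, D., and Zumbrun, K.}
Asymptotic behavior of multidimensional scalar viscous shock fronts.
{\em Indiana Univ. Math. J. 49} (2000), 427--474.

\bibitem{HZ2}
{\sc Hoff, D., and Zumbrun, K.}
Pointwise Green's function bounds for multidimensional scalar viscous shock fronts.
{\em J. Differential Equations 183} (2002), 368--408.

\bibitem{Kang}
{\sc Kang, M.-J.}
$L^2$-type contraction for shocks of scalar viscous conservation laws with strictly convex flux.
{\em J. Math. Pures Appl. 145} (2021), 1--43.

\bibitem{KO1}
{\sc Kang, M.-J., and Oh, H.}
$L^2$ decay for large perturbations of viscous shocks for multi-D Burgers equation.
arXiv:2403.08445 (2024).

\bibitem{KO2}
{\sc Kang, M.-J., and Oh, H.}
Decay of large solutions around shocks to multi-D viscous conservation law with strictly convex flux.
arXiv preprint (January 2025).

\bibitem{KV}
{\sc Kang, M.-J., and Vasseur, A.~F.}
$L^2$-contraction for shock waves of scalar viscous conservation laws.
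{\em Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 34} (2017), 139--156.

\bibitem{KVW}
{\sc Kang, M.-J., Vasseur, A.~F., and Wang, Y.}
$L^2$-contraction of large planar shock waves for multi-dimensional scalar viscous conservation laws.
{\em J. Differential Equations 267} (2019), 2737--2791.

\bibitem{KM}
{\sc Kenig, C.~E., and Merle, F.}
Asymptotic stability and Liouville theorem for scalar viscous conservation laws in cylinders.
{\em Comm. Pure Appl. Math. 59} (2006), 769--796.

\bibitem{Leger}
{\sc Leger, N.}
$L^2$ stability estimates for shock solutions of scalar conservation laws using the relative entropy method.
{\em Arch. Ration. Mech. Anal. 199} (2011), 761--778.

\bibitem{Lieberman}
{\sc Lieberman, G.~M.}
{\em Second Order Parabolic Differential Equations}.
World Scientific, 1996.

\bibitem{MNT}
{\sc Matano, H., Nara, M., and Taniguchi, M.}
Stability of planar waves in the Allen--Cahn equation.
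{\em Comm. Partial Differential Equations 34} (2009), 976--1002.

\bibitem{Nash}
{\sc Nash, J.}
Continuity of solutions of parabolic and elliptic equations.
{\em Amer. J. Math. 80} (1958), 931--954.

\bibitem{Serre}
{\sc Serre, D.}
$L^2$-type Lyapunov functions for hyperbolic scalar conservation laws.
arXiv:2106.00337 (2021).

\bibitem{SW}
{\sc Shi, R., and Wang, W.}
Nonlinear stability of large perturbation around the viscous shock wave for the 2D scalar viscous conservation law.
{\em Indiana Univ. Math. J. 65} (2016).

\end{thebibliography}

\end{document}
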